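\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\renewcommand{\AA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}

\title{Stable irrationality of cubic bundles and cubic sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

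\begin{abstract}
We prove that a very general complex hypersurface of bidegree $(2,3)$ in $\PP^1\times\PP^n$ is not retract rational for any $n\geq 4$, and we settle the stable rationality problem for very general hypersurfaces of every bidegree in $\PP^1\times \PP^n$. We also show that a very general cubic section of a smooth projective variety is not retract rational, unless possibly the variety is a linear space or a quadric. Neither result has an upper bound on the dimension. Both come from a substitution principle, which carries an obstruction from one affine cubic over $\CC((t))$ to a linear system by replacing the variables of the cubic with the equations of a curve of positive genus.
\end{abstract}

\maketitle

\section{Introduction}

Take three forms $f_0,f_1,f_2$ of degree $e$ on $\PP^n$, and let $X\subseteq \PP^1\times \PP^n$ be the hypersurface with affine equation $f_0+xf_1+x^2f_2=0$. Once $n$ is large, the projection $X\to\PP^1$ has many sections by Tsen's theorem. For $e=2$, a section makes $X$ rational. For $e=3$, it makes $X$ unirational \cite{Kol02}, and it is natural to wonder whether more is true. Does a cubic bundle, like a quadric bundle, become rational, or at least stably rational, when its fibers have large enough dimension? We show that for a very general bundle this never happens.

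\begin{theorem}\label{thm:bundles}
Let $m,n\geq 1$, $d\geq 2$ and $e\geq 3$. If $d=2$, assume that $n\geq m+3$. Then a very general complex hypersurface of bidegree $(d,e)$ in $\PP^m\times\PP^n$ is not retract rational. In particular, it is not stably rational.
\end{theorem}

Some restriction is needed when $d=2$, since for $m\geq 2^n$ the quadric bundle over $\PP^n$ has a rational section. For $m=1$, the theorem completes the classification.

\begin{cor}\label{cor:classification}
Let $n\geq 2$ and $d,e\geq 1$. A very general complex hypersurface of bidegree $(d,e)$ in $\PP^1\times \PP^n$ is rational if $d=1$ or $e\leq 2$, and is not stably rational otherwise.
\end{cor}

Bidegree $(2,3)$ in $\PP^1\times \PP^n$ was treated by Krylov and Okada \cite{KO20} for $n=3$, and by Nicaise and Ottem \cite{NO22} for $n=4$. Further results on products of projective spaces, building on work of Schreieder \cite{Sch19} and Lange and Schreieder \cite{LS25}, appear in \cite{LZ25,FL26}. Very recently, Hotchkiss \cite{Hot26} and B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ26} proved that very general hypersurfaces of degree at least $5$, respectively $4$, are stably irrational in every dimension. Liang and Xu \cite{LX26} extended this to products. They handle $\PP^m\times\PP^n$ when $d,e\geq 4$, and $\PP^n\times\PP^n$ when $d,e\geq 2$ and $d+e\geq 5$. For $e=3$ and fixed $m$ and $d$, however, the earlier results known to us reach only finitely many $n$.

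The same method applies to cubic sections of almost any variety.

\begin{theorem}\label{thm:sections}
Let $Y$ be a smooth complex projective variety of dimension at least $2$, and let $L$ be a very ample line bundle which does not embed $Y$ as a linear space or a quadric. Then a very general member of $|L^{\otimes 3}|$ is not retract rational. The same holds for $|L'|$ whenever $L'$ is very ample and $L'\otimes L^{\otimes -3}$ has a nonzero section.
\end{theorem}

The two excluded cases are cubic hypersurfaces and intersections of a quadric with a cubic. We prove nothing about them. They are known in some small dimensions (see \cite{EGFS25} for cubic threefolds) and remain open in general.

Our technique starts from a single cubic polynomial. Call a polynomial over a field \emph{obstructed} if the generic point of its smooth affine zero locus is not rationally equivalent to zero (see Definition~\ref{defn:obstructed}). We show that
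\[
w^3+w+ty_1^2+y_1y_2^2+y_2y_3^2+\cdots+y_{\ell-1}y_\ell^2
\]
is obstructed over $\CC((t))$ for every $\ell\geq 1$. Since there is only one parameter $t$, we can take it to be a function on a curve, and then use the following result (see Theorem~\ref{thm:weighted} for a more flexible version).

\begin{theorem}[Substitution Principle]\label{thm:substitution}
Let $Y$ be a smooth complex projective variety of dimension $r+1$, and let $L'$ be a very ample line bundle, trivialized on an affine open set $M\subseteq Y$. Suppose that $g_1,\dots,g_r\in \cO(M)$ cut out a smooth irreducible curve $C$ of positive genus. Let $\Phi\in \cO(M)[z_1,\dots,z_r]$ be a polynomial whose restriction to the generic point of $C$ is obstructed. If $\Phi(\lambda g_1,\dots,\lambda g_r)$ extends to a section of $L'$ for every $\lambda\in\CC$, then a very general member of $|L'|$ is not retract rational.
\end{theorem}

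This is an instance of the specialization method \cite{Voi15,CTP16}, in the form that uses $R$-equivalence \cite{CT19}. As in \cite{NS19,NO22}, we exploit a piece of the special fiber that is visibly irrational. We produce that piece by rescaling normal coordinates, a device also used in \cite{BBPZ26}. Because we specialize rational curves, the argument does not rule out a decomposition of the diagonal. In this respect the results of \cite{LX26} are stronger where they apply.

In \S\ref{sec:background}, we fix terminology and recall how points and rational curves specialize. In \S\ref{sec:cubics}, we construct two series of obstructed cubics. In \S\ref{sec:substitution}, we prove the Substitution Principle. The curve sections of $\PP^1\times\PP^n$ are rational, and in \S\ref{sec:triangles} we replace them by the curve of vertices of a family of triangles. Theorems~\ref{thm:bundles} and~\ref{thm:sections} are then deduced in \S\ref{sec:proofs}.

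\section{Background and definitions}\label{sec:background}

All fields in this paper contain $\CC$, so $-1$ is always a square. The genus of a curve means the genus of its smooth projective model. We use the basic properties of Chow groups from \cite{Ful98}, mostly for varieties that are not proper.

\begin{defn}
A variety $X$ is \emph{retract rational} if the identity map of some dense open set $W\subseteq X$ factors as $W\to W'\to W$, with $W'$ open in an affine space.
\end{defn}

This is a birational property, it is preserved by extension of the ground field, and it follows from stable rationality. A very general member of a complex family is isomorphic to the geometric generic member, compatibly with an isomorphism of the ground fields \cite[Lemma~2.1]{Via13}. It therefore suffices to show that the geometric generic member is not retract rational.

\begin{defn}\label{defn:obstructed}
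Let $U$ be a geometrically integral variety over a field $k$. We write $\delta_U$ for the tautological $k(U)$-point of $U$. We say that $U$ is \emph{obstructed} if $[\delta_U]\neq 0$ in $\CH_0(U_{k(U)})$. A polynomial in $k[z_1,\dots,z_r]$ is \emph{obstructed} if it is absolutely irreducible and the smooth locus of its zero set in $\AA^r_k$ is obstructed.
\end{defn}

The order of $[\delta_U]$ is the relative torsion order studied by Lange and Schreieder \cite{LS25}.

\begin{remark}\label{rmk:descent}
The class $[\delta_U]$ is compatible with restriction to open sets and with field extensions. So $U$ is obstructed as soon as some dense open subset of $U_{k'}$ is obstructed, for some field $k'\supseteq k$.
\end{remark}

We will need two standard facts about a ring of power series $\kappa[[s]]$.

\begin{lemma}\label{lem:hensel}
Let $\cU$ be a smooth $\kappa[[s]]$-scheme with irreducible generic fiber, and let $p$ be a $\kappa$-point of the special fiber. The sections of $\cU$ through $p$ are Zariski dense in the generic fiber.
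\end{lemma}
\begin{proof}
Choose an \'etale map from a neighborhood of $p$ to $\AA^N_{\kappa[[s]]}$ sending $p$ to the origin. By Hensel's lemma, it identifies the sections through $p$ with $(s\kappa[[s]])^N$. This set is dense in $\AA^N_{\kappa((s))}$, so the sections cannot lie in a subvariety of dimension less than $N$.
\end{proof}

Two $\kappa$-points $p,p'$ of a scheme are \emph{joined by a chain} if there are morphisms $\gamma_1,\dots,\gamma_j$ from $\PP^1_\kappa$ to the scheme with $\gamma_1(0)=p$, $\gamma_i(\infty)=\gamma_{i+1}(0)$ and $\gamma_j(\infty)=p'$. The next lemma is the specialization of $R$-equivalence of Koll\'ar \cite{Kol04} and Madore \cite{Mad05}. We recall the proof to make clear that no smoothness is needed.

\begin{lemma}\label{lem:chain}
Let $\cX$ be a projective $\kappa[[s]]$-scheme, and let $\gamma$ be a morphism from $\PP^1_{\kappa((s))}$ to its generic fiber. Then the specializations of $\gamma(0)$ and $\gamma(\infty)$ are joined by a chain in the special fiber.
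\end{lemma}
\begin{proof}
The map $\gamma$ extends to a surface obtained from $\PP^1_{\kappa[[s]]}$ by finitely many blowups at closed points. We claim that any two $\kappa$-points in the special fiber of such a surface are joined by a chain, and we argue by induction on the number of blowups. Nonconstant maps from $\PP^1_\kappa$ lift to a blowup. Two $\kappa$-points of the blowup with the same image are either equal, or lie on an exceptional curve isomorphic to $\PP^1_\kappa$. This proves the claim, and the lemma follows.
\end{proof}

\section{Obstructed cubics in any number of variables}\label{sec:cubics}

For $\ell\geq 1$, consider the polynomial
\[
P_\ell(t)=w^3+w+ty_1^2+y_1y_2^2+\cdots+y_{\ell-1}y_\ell^2
\]
in the $\ell+1$ variables $w,y_1,\dots,y_\ell$. Homogenizing with a variable $v$ and then setting $y_\ell=1$, we get a polynomial
\[
S_\ell(t)=\left(w^3+v^2w+tvy_1^2+y_1y_2^2+\cdots+y_{\ell-1}y_\ell^2\right)\big|_{y_\ell=1}
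\]
in the $\ell+1$ variables $v,w,y_1,\dots,y_{\ell-1}$. We also set $S_0(t)=v^3+v$.

\begin{theorem}\label{thm:cubics}
Over $\CC((t))$, the polynomial $P_\ell(t)$ is obstructed for every $\ell\geq 1$, and the polynomial $z_1^2-tz_2^2+S_\ell(t)$ is obstructed for every $\ell\geq 0$.
\end{theorem}

We will add one variable at a time, by passing to a double cover twisted by a new parameter. Adding variables and parameters together is a familiar way to get irrational cubics over fields of large transcendence degree \cite{CL17,CT18}. The shape of $P_\ell$ lets us merge all of the parameters into one. For the induction to run, we need a property stronger than being obstructed.

Fix a field $k$ and an element $a\in k^\times$. For a scheme $U$ of finite type over an extension of $k$, a \emph{norm} is a zero-cycle pushed forward from $U\otimes_k k[z]/(z^2-a)$. Let $\overline Z(U)$ be the group of zero-cycles modulo norms. It is the $\mathbb F_2$-vector space with basis the closed points in whose residue field $a$ is not a square. Let $A(U)$ be the quotient of $\CH_0(U)$ by the classes of norms. These groups depend only on the square class of $a$.

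\begin{defn}
A smooth geometrically integral variety $U$ over a field $k'\supseteq k$ is \emph{moving} (with respect to $a$) if the class of $\delta_U$ in $A(U_{k'(U)})$ is not in the image of $A(U)$.
\end{defn}

A moving variety is obstructed. As in Remark~\ref{rmk:descent}, a variety that becomes moving over a larger field is itself moving. The induction starts from curves of genus one.

\begin{example}\label{ex:elliptic}
Let $E$ be the elliptic curve $y^2+w^3+w=0$, let $k'$ be any field, and let $U\subseteq E_{k'}$ be a dense open set. Adding points in the group law gives a homomorphism
\[
\CH_0(U_{k'(E)})\longrightarrow E(k'(E))/E(k')=\End(E).
\]
It sends $[\delta_U]$ to $1$ and kills the image of $\CH_0(U)$. Taking $k'=\CC((\sqrt t))$, we see that $P_1(t)$ is obstructed over $\CC((t))$.

Now let $k=\CC(a)$ with $a$ an indeterminate, let $b\in\{1,a\}$, and let $U$ be a dense open subset of the curve $by^2+w^3+w=0$ over $k$. Over $k'=k(\sqrt a)$ it is an open subset of $E_{k'}$. The resulting action of $\operatorname{Gal}(k'/k)$ on $\End(E)$ is trivial, because the twist is by the central automorphisms $\pm1$. Thus the composition
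\[
\CH_0(U_{k(U)})\longrightarrow \CH_0(U_{k'(U)})\longrightarrow\End(E)
\]
sends norms into $2\End(E)$. Since $1\notin 2\End(E)$, the curve $U$ is moving with respect to $a$.
\end{example}

\begin{lemma}\label{lem:spread}
Let $U$ be a smooth geometrically integral variety over $k'$ that is not moving. Then there are a zero-cycle $c$ on $U$ and a dense open set $U'\subseteq U$ such that $[p]=c_K$ in $A(U_K)$ for every field $K\supseteq k'$ and every $p\in U'(K)$.
\end{lemma}
\begin{proof}
For some $c$, the class $[\delta_U]-c_{k'(U)}$ is the class of a norm. Spreading out, we find $U'$ such that the diagonal minus $c\times U'$ is rationally equivalent on $U\times U'$ to a cycle pushed forward from $(U\times U')\otimes_k k[z]/(z^2-a)$. Extend scalars to $K$ and apply the Gysin map for $U_K\times\{p\}$. This map exists because $U'$ is smooth, and it commutes with proper pushforward.
\end{proof}

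The heart of the induction is a specialization map from a twisted double cover, or more generally a conic bundle, to its branch locus. For surfaces, it is related to the way the fixed curve of an involution obstructs stable linearizability \cite{BP13}.

\begin{lemma}\label{lem:branch}
Let $\kappa\supseteq k$ be a field, $R=\kappa[[s]]$ and $K=\kappa((s))$. Let $V\subseteq \AA^r_\kappa$ be open, with $r\geq 2$, and let $F\subseteq V$ be the zero scheme of a nonzero function $f\in\cO(V)$. Let $X'\subseteq V_K\times\AA^2$ be defined by
\[
s(z_1^2-az_2^2)+f=0.
\]
Then there is a homomorphism $\sigma\colon A(X')\to A(F)$, compatible with extensions of $\kappa$, which sends each solution in $V(R)\times R^2$ to the reduction modulo $s$ of its component in $V(R)$.
\end{lemma}
\begin{proof}
Let $\pi\colon X'\to V_K$ be the projection. For a closed point of $V_K$, take its closure in $V_R$ and then the cycle of the special fiber, which may be empty. This defines a map $\spe$ from zero-cycles on $V_K$ to zero-cycles on $V$. It takes norms to norms and commutes with extensions of $\kappa$. We will show that $\spe\circ\,\pi_*$ induces $\sigma$.

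We use the following observation repeatedly. Let $\cO$ be a discrete valuation ring containing $k$, with uniformizer $\varpi$, and suppose that $a$ is not a square in its residue field. Then
\begin{equation}\label{eq:normform}
z_1^2-az_2^2=\varpi^{2j}q,\qquad j=\min(\ord z_1,\ord z_2),
\end{equation}
for any $(z_1,z_2)\neq (0,0)$ in the fraction field, where $q$ is a unit whose reduction is again a value of the form $z_1^2-az_2^2$.

\smallskip
\emph{Step 1: $\spe\circ\,\pi_*$ takes values in the subgroup $\overline Z(F)\subseteq \overline Z(V)$.} Let $P\in X'$ be a closed point. The finite extension $K(P)/K$ has some ramification index $e_P$ and residue field $\kappa_P$. If $\spe\pi_*[P]$ is nonzero, then it is $e_P$ times the pushforward of the point $\Spec \kappa_P\to V$ obtained by reduction. Suppose that this point is not in $F$. Then $f$ is a unit in the valuation ring of $K(P)$, so $z_1^2-az_2^2$ has valuation $-e_P$. By \eqref{eq:normform}, either $a$ is a square in $\kappa_P$ or $e_P$ is even. In both cases $\spe\pi_*[P]$ is a norm.

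\smallskip
\emph{Step 2: a formula for principal divisors.} Let $B\subseteq X'$ be an integral closed curve and $\varphi\in K(B)^\times$. We must show that $\spe\pi_*\dv_B(\varphi)$ vanishes in $A(F)$. Let $\widetilde B$ be the normal curve with function field $K(B)$ that is proper over $V_K$. At a point of $\widetilde B$ that does not lie over $B$, one of $z_1,z_2$ has a pole while $z_1^2-az_2^2$ does not. By \eqref{eq:normform}, $a$ is a square in the residue field of such a point. So we may replace $\dv_B(\varphi)$ by $\dv_{\widetilde B}(\varphi)$. If $\pi(B)$ is a point, then $\widetilde B$ is complete and $\pi_*\dv_{\widetilde B}(\varphi)=0$.

Otherwise, let $\mathcal B$ be the normalization in $K(B)$ of the closure of $\pi(B)$ in $V_R$. It is an excellent normal scheme with generic fiber $\widetilde B$, and it has a finite map to $V_R$, which we still call $\pi$. For a prime divisor $\Gamma\subseteq\mathcal B$, consider the tame symbol
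\[
\partial_\Gamma=\pm\left(s^{\ord_\Gamma\varphi}/\varphi^{\ord_\Gamma s}\right)\big|_\Gamma .
\]
The local ring of $\mathcal B$ at a closed point $x$ of the special fiber has dimension two. The reciprocity law for such a ring (the fact that the Gersten sequence is a complex \cite{Kat86}) says that $\sum_{\Gamma\ni x}\ord_{x}(\partial_\Gamma)=0$. If $\Gamma$ is the closure of a point $P\in\widetilde B$, then $\partial_\Gamma=s^{\ord_P\varphi}$. Summing over $x$ and pushing forward, we obtain an equality of zero-cycles on $V$:
\begin{equation}\label{eq:reciprocity}
\spe\pi_*\dv_{\widetilde B}(\varphi)=-\sum_\Gamma\pi_*\dv_\Gamma(\partial_\Gamma),
\end{equation}
where $\Gamma$ runs over the components of the special fiber of $\mathcal B$.

\smallskip
\emph{Step 3: each term of \eqref{eq:reciprocity} lies in $\overline Z(F)$ and vanishes in $A(F)$.} If $\pi(\Gamma)\subseteq F$, the term is rationally equivalent to zero on $F$. If $a$ is a square in $\kappa(\Gamma)$, the term is a norm. In the remaining case, $f$ is a unit at the generic point of $\Gamma$, and \eqref{eq:normform} gives $s=-f/(\varpi^{2j}q)$ there. Writing $i=\ord_\Gamma\varphi$, we find
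\[
\partial_\Gamma=\pm\left((f/q)^{i}\,(\varphi/\varpi^{i})^{2j}\right)\big|_\Gamma .
\]
The function $q|_\Gamma$ is a norm from $\kappa(\Gamma)(\sqrt a)$, as is every square, so the divisors of these functions are norms. Modulo norms, the term is therefore $i\cdot\pi_*\dv_\Gamma(f)$. By the projection formula, $\pi_*\dv_\Gamma(f)$ is the intersection of the Cartier divisor $F$ with the one-cycle $\pi_*[\Gamma]$. Its class in $\CH_0(F)$ depends only on the class of $\pi_*[\Gamma]$ in $\CH_1(V)$ \cite[\S2.6]{Ful98}. But $\CH_1(V)=0$, since $V$ is open in $\AA^r$ and $r\geq 2$.
\end{proof}

\begin{prop}\label{prop:step}
Let $V\subseteq\AA^r_k$ be open, with $r\geq 2$. Let $f\in\cO(V)$ be a nonzero function whose zero scheme $F$ is smooth, geometrically integral and moving. Over $k(s)$, define
\[
X'=\{s(z_1^2-az_2^2)+f=0\}\subseteq V\times\AA^2,\qquad X=X'\cap\{z_2=0\},\qquad X^\circ=X\cap\{z_1\neq 0\}.
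\]
\begin{enumerate}
\item The varieties $X$ and $X'$ are moving over $k((s))$.
\item The variety $X^\circ$ is moving over $k(s)$.
\end{enumerate}
\end{prop}
\begin{proof}
All three varieties are smooth and geometrically integral, because $f$ has a simple zero along the smooth divisor $F$.

(1) Suppose that $X_{k((s))}$ is not moving, and take $c$ and $U'$ as in Lemma~\ref{lem:spread}. Let $\kappa=k(F)$ and $K=\kappa((s))$. The equation of $X$ defines a smooth scheme over $\kappa[[s]]$ with special fiber $F_\kappa\times\AA^1$. By Lemma~\ref{lem:hensel}, the point $(\delta_F,0)$ lifts to a point $p\in U'(K)$. Push the equality $[p]=c_K$ forward to $X'_K$ and apply Lemma~\ref{lem:branch}. This gives $[\delta_F]=\sigma(c)_\kappa$ in $A(F_\kappa)$, with $\sigma(c)\in A(F)$, contradicting the assumption that $F$ is moving. The proof for $X'$ is the same.

(2) Let $\Omega$ be the function field of $X$. Since $s=-f/z_1^2$, we have $\Omega=k(V)(z_1)$, which is purely transcendental over $k$. By homotopy invariance and localization, $\CH_0(F)\to\CH_0(F_\Omega)$ is surjective.

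Suppose that $X^\circ$ is not moving. The complement of $X^\circ$ in $X$ is $F_{k(s)}$. By localization, the class of $\delta_X$ in $A(X_\Omega)$ is the sum of a class defined over $k(s)$ and a class supported on $F_\Omega$. We have just seen that the second class is also defined over $k(s)$. So $X$ is not moving over $k(s)$, which contradicts (1).
\end{proof}

Before giving the induction in general, we work out how two parameters merge in the first step.

\begin{example}
By Example~\ref{ex:elliptic}, the curve $w^3+w+ay_1^2=0$, $y_1\neq 0$, is moving over $\CC(a)$. By Proposition~\ref{prop:step}, so is the surface
\[
w^3+w+ay_1^2+sy_1y_2^2=0,\qquad y_1y_2\neq 0,
\]
over $\CC(a,s)$. Replacing $(y_1,y_2)$ by $(sy_1,y_2/s)$ turns this equation into $P_2(as^2)=0$. The surface is thus defined over the subfield $\CC(t)$ with $t=as^2$. It is moving over this smaller field too, and we can start again.
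\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:cubics}]
The polynomials $P_\ell(t)$ are absolutely irreducible, by induction and Eisenstein's criterion in the variable $y_\ell$. So are the polynomials $z_1^2-tz_2^2+S_\ell(t)$, since $S_\ell(t)\neq 0$.

Let $V_\ell\subseteq\AA^{\ell+1}$ be the open set $y_1\cdots y_\ell\neq 0$, and let $Z_\ell(t)\subseteq V_\ell$ be the zero scheme of $P_\ell(t)$ over $\CC(t)$. It is smooth, as $\partial P_\ell/\partial y_\ell$ is a unit. We claim that $Z_\ell(t)$ is moving with respect to $t$. For $\ell=1$, this is Example~\ref{ex:elliptic}.

Assume the claim for some $\ell\geq 1$. Let $k=\CC(a)$, and embed $\CC(t)\subseteq k(s)$ and $\CC((t))\subseteq k((s))$ by
\[
t=as^{2^\ell}.
\]
Then $t$ and $a$ have the same square class. Set $\nu=(-1)^\ell$, and replace $y_j$ by $s^{\nu(-2)^{\ell-j}}y_j$ for $1\leq j\leq \ell$. This fixes $y_{j-1}y_j^2$ for $2\leq j\leq \ell$, multiplies $y_1^2$ by $s^{-2^\ell}$, and multiplies $y_\ell$ by $s^{\nu}$. After also rescaling $z_1$ and $z_2$ by suitable powers of $s$, we get a diagonal change of variables over $k(s)$ which transforms
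\begin{equation}\label{eq:rescale}
P_\ell(t)+y_\ell(z_1^2-tz_2^2)\qquad\text{into}\qquad P_\ell(a)+sy_\ell(z_1^2-az_2^2).
\end{equation}

We now apply Proposition~\ref{prop:step} with $V=V_\ell$ and $f=P_\ell(a)/y_\ell$, so that $F=Z_\ell(a)$. Setting $z_2=0$ and $z_1=y_{\ell+1}$ in \eqref{eq:rescale}, we see that $X^\circ\cong Z_{\ell+1}(t)_{k(s)}$. Part (2) of the proposition then gives the claim for $\ell+1$.

In the same way, $X$ is an open subset of the hypersurface $P_{\ell+1}(t)=0$ over $k(s)$. By part (1) and Remark~\ref{rmk:descent}, the polynomial $P_{\ell+1}(t)$ is obstructed over $\CC((t))$. The polynomial $P_1(t)$ was treated in Example~\ref{ex:elliptic}.

Next, \eqref{eq:rescale} identifies $X'$ with the open subset $vy_1\cdots y_\ell\neq 0$ of the projective cubic
\[
w^3+v^2w+tvy_1^2+y_1y_2^2+\cdots+y_{\ell-1}y_\ell^2+y_\ell(z_1^2-tz_2^2)=0
\]
over $k(s)$. This subset lies in the chart $y_\ell=1$, where the equation is $z_1^2-tz_2^2+S_\ell(t)=0$. By part (1) again, this polynomial is obstructed over $\CC((t))$ for every $\ell\geq 1$.

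Finally, for $z_1^2-tz_2^2+S_0(t)$, take $F$ to be the affine plane curve $y^2+v^3+v=0$ over $\CC(a)$, which is moving by Example~\ref{ex:elliptic}. The statement follows from part (1) for $X$, with $s=-t$.
\end{proof}

\section{Substitution into obstructed polynomials}\label{sec:substitution}

We now turn obstructed varieties over the function field of a curve into obstructions over $\CC$. The idea is that a chain of rational curves starting from the generic point is trapped. It cannot move along the base, because the base has positive genus, and it cannot reach the boundary of the fiber, because the fiber is obstructed.

\begin{prop}\label{prop:trap}
Let $\cU$ be a smooth quasi-projective scheme over $\CC[[\eps]]$ with geometrically integral generic fiber and integral special fiber $U$. Suppose that there is a dominant morphism $\rho\colon U\to C$ to a smooth curve of positive genus whose generic fiber is obstructed. Then the geometric generic fiber of $\cU$ is not retract rational.
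\end{prop}
\begin{proof}
Suppose otherwise. After replacing $\eps$ by a root, which does not change $U$, we may assume that the identity of a dense open subset $W$ of the generic fiber factors as $W\to W'\to W$ over $\CC((\eps))$, with $W'$ open in an affine space. Let $\cX$ be a projective closure of $\cU$ over $\CC[[\eps]]$.

Set $K=\CC(U)$. Let $p=\delta_U\in U(K)$, and let $p'\in U(\CC)\subseteq U(K)$. By Lemma~\ref{lem:hensel}, we can lift $p$ and $p'$ to $K[[\eps]]$-points of $\cU$ whose generic points lie in $W$. The line through their images in $W'$ gives a morphism from $\PP^1_{K((\eps))}$ to $\cX$ that joins these two generic points. By Lemma~\ref{lem:chain}, the points $p$ and $p'$ are joined by a chain in the special fiber of $\cX_{K[[\eps]]}$, which contains $U_K$ as an open set.

Let $G\subseteq U_K$ be the fiber over the point $\rho(p)\in C(K)$. It is the base change to $K$ of the generic fiber of $\rho$, and $p$ is its tautological point. So $[p]\neq 0$ in $\CH_0(G)$.

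Let $\gamma$ be a curve of the chain, and suppose that $\gamma(0)$ lies in $G$ and has nonzero class in $\CH_0(G)$. The open set $D=\gamma^{-1}(U_K)\subseteq\PP^1_K$ contains $0$ and is proper over $U_K$. The map $D\to C_K$ is constant because $C$ has positive genus, so we have a proper map $D\to G$. If $\infty\notin D$, then $[0]=0$ in $\CH_0(D)$, and pushing forward gives $[\gamma(0)]=0$, a contradiction. Hence $\infty\in D$, and $\gamma(\infty)$ is a point of $G$ with the same class as $\gamma(0)$.

By induction along the chain, $p'$ lies in $G$. This is impossible, since $\rho(p')$ is a $\CC$-point of $C$, while $\rho(p)$ is the generic point.
\end{proof}

For Theorem~\ref{thm:bundles}, we need to rescale the $g_i$ at different rates and to allow small error terms.

\begin{theorem}\label{thm:weighted}
Let $Y$ be a smooth complex projective variety of dimension $r+1\geq 2$. Let $L'$ be a very ample line bundle trivialized on an affine open set $M$, and regard $\Lambda=H^0(Y,L')$ as a subspace of $\cO(M)$. Suppose that the zero scheme of $g_1,\dots,g_r\in\cO(M)$ is a smooth irreducible curve $C$ of positive genus. Let $b_1,\dots,b_r$ be positive integers, and let $\Phi\in\cO(M)[\eps,z_1,\dots,z_r]$ satisfy the following conditions.
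\begin{enumerate}
\item The function $\Phi(\eps,g_1/\eps^{b_1},\dots,g_r/\eps^{b_r})$ lies in $\Lambda\otimes\CC[\eps^{\pm1}]$.
\item The polynomial $\Phi_0=\Phi(0,z_1,\dots,z_r)|_C$ is obstructed over $\CC(C)$.
\end{enumerate}
Then a very general member of $|L'|$ is not retract rational.
\end{theorem}
\begin{proof}
Over $\CC[[\eps]]$, let $\mathcal M\subseteq M\times\AA^r$ be defined by the equations $g_i=\eps^{b_i}z_i$. Its generic fiber is $M_{\CC((\eps))}$ and its special fiber is $C\times\AA^r$. It is smooth over $\CC[[\eps]]$, since the $dg_i$ are independent along $C$.

Choose a basis $\lambda_j$ of $\Lambda$ and power series $\alpha_j\in\CC[[\eps]]$ that are algebraically independent over $\CC(\eps)$. Let $\mathcal H\subseteq\mathcal M$ be the hypersurface
\[
\Phi+\eps\sum_j\alpha_j\lambda_j=0.
\]
By (1), on the generic fiber this equation reads $\sum_j\beta_j\lambda_j=0$, where the $\beta_j\in\CC((\eps))$ are algebraically independent over $\CC$. So the generic fiber of $\mathcal H$ is an open subset of a base change of the generic member of $|L'|$. It is smooth and geometrically integral by Bertini's theorem.

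The special fiber of $\mathcal H$ is the hypersurface $\Phi_0=0$ in $C\times\AA^r$. Let $U$ be its open subset where some $\partial\Phi_0/\partial z_i$ is nonzero. Then $U\to C$ is smooth, and by (2) its generic fiber is geometrically integral and obstructed. In particular, $U$ is integral. Let $\cU$ be obtained from $\mathcal H$ by removing the complement of $U$ in the special fiber. By the Jacobian criterion, $\cU$ is smooth over $\CC[[\eps]]$. Proposition~\ref{prop:trap} now shows that the geometric generic member of $|L'|$ is not retract rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:substitution}]
The hypothesis implies that the coefficient of each power of $\lambda$ in $\Phi(\lambda g_1,\dots,\lambda g_r)$ lies in $\Lambda$. Apply Theorem~\ref{thm:weighted} with all $b_i=1$.
\end{proof}

\section{A family of triangles}\label{sec:triangles}

On $\PP^1\times\PP^n$, a curve of positive genus needs equations of higher degree, and we cannot afford to substitute these into an arbitrary cubic. We will instead find two equations which can be substituted into a binary quadratic form, thanks to a cancellation.

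Set $h(x)=x^2+x$. On $\AA^3$ with coordinates $x,u_1,u_2$, let
\[
g_1=u_2(1-u_1)-h(x),\qquad g_2=u_1^2-u_1-u_2,\qquad T=g_1^2+u_1g_1g_2+u_2g_2^2.
\]
Expanding, we find that the terms of degree greater than $3$ in $u_1,u_2$ cancel:
\begin{equation}\label{eq:triangle}
T=h(x)^2-h(x)\left(u_1^3-u_1^2-3u_1u_2+2u_2\right)+u_2^2\left(u_2-u_1+1\right).
\end{equation}

\begin{remark}
The polynomial $T$ is the product of $\theta^2-u_1\theta+u_2$ over the three roots $\theta$ of $\theta^3-\theta^2=h(x)$. For general $x$ it defines a triangle in the $(u_1,u_2)$-plane, and the equations $g_1=g_2=0$ cut out the three vertices.
\end{remark}

\begin{lemma}\label{lem:triangle}
The scheme $C=\{g_1=g_2=0\}\subseteq\AA^3$ is a smooth irreducible curve of genus one, and $t=x$ is a local parameter on $C$ at the origin. Over the completion $\CC((t))$ of $\CC(C)$ at this point, the form $z_1^2+u_1z_1z_2+u_2z_2^2$ is equivalent to $z_1^2-tz_2^2$.
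\end{lemma}
\begin{proof}
Eliminating $u_2=u_1^2-u_1$ identifies $C$ with the plane curve
\[
(x+\tfrac12)^2=\tfrac14-u_1(1-u_1)^2.
\]
The critical values of $u_1(1-u_1)^2$ are $0$ and $4/27$, so the cubic on the right has distinct roots. The tangent line at the origin is $x+u_1=0$, so both $x$ and $u_1$ are local parameters there. The discriminant of the form is $u_1^2-4u_2=u_1(4-3u_1)$, which has valuation one. It is therefore $t$ times a square in $\CC((t))$, and completing the square finishes the proof.
\end{proof}

The only term of \eqref{eq:triangle} that exceeds bidegree $(2,3)$ is $h(x)^2$. We remove it by forcing another coordinate $u_3$ to be very close to $x$ and using $h(x)h(u_3)$ in its place.

\begin{prop}\label{prop:bidegree}
Let $Y$ be a smooth complex projective variety containing $M=\AA^m\times\AA^n$ as an open set, with $m\geq 1$. Let $L'$ be a very ample line bundle, trivialized on $M$, whose sections include all polynomials of bidegree at most $(d,3)$. Suppose that either
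\begin{enumerate}
\item $d=2$ and $n\geq m+3$, or
\item $d=3$ and $(m,n)=(1,3)$.
\end{enumerate}
Then a very general member of $|L'|$ is not retract rational.
\end{prop}
\begin{proof}
Write $x,x_2,\dots,x_m$ for the coordinates on $\AA^m$ and $u_1,\dots,u_n$ for those on $\AA^n$. The $m+n-1$ functions
\[
g_1,\quad g_2,\quad u_3-x,\quad u_4,\dots,u_n,\quad x_2,\dots,x_m
\]
cut out a copy of the curve $C$ of Lemma~\ref{lem:triangle}. Set $\ell=m+n-4$ and
\[
\Phi=z_1^2+u_1z_1z_2+u_2z_2^2+S_\ell(x)+\eps\,h(x)(u_3+x+1)\,v.
\]
This is a polynomial over $\cO(M)[\eps]$ in $m+n-1$ variables, namely $z_1,z_2$ and the $\ell+1$ variables of $S_\ell$. By Lemma~\ref{lem:triangle}, the polynomial $\Phi_0$ becomes $z_1^2-tz_2^2+S_\ell(t)$ after a linear change of variables over $\CC((t))$. By Theorem~\ref{thm:cubics} and Remark~\ref{rmk:descent}, it is obstructed over $\CC(C)$.

It remains to check condition (1) of Theorem~\ref{thm:weighted}. We substitute
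\[
z_1=g_1/\eps,\qquad z_2=g_2/\eps,\qquad v=(u_3-x)/\eps^3.
\]
In case (2) we have $\ell=0$, and there are no other variables. In case (1) we have $2m-2\leq\ell-1$, and we substitute $y_{2i-2}=x_i/\eps$ for $2\leq i\leq m$. For the remaining $n-3$ variables, which include $w$, we substitute $u_4/\eps,\dots,u_n/\eps$.

Since $(u_3+x+1)(u_3-x)=h(u_3)-h(x)$, the terms of $\Phi$ other than $S_\ell(x)$ add up to
\[
\eps^{-2}\left(T-h(x)^2+h(x)h(u_3)\right).
\]
This has bidegree at most $(2,3)$ by \eqref{eq:triangle}. In case (2), the polynomial $S_0=v^3+v$ has bidegree at most $(3,3)$ after substitution. In case (1), the terms $w^3$, $v^2w$ and $xvy_1^2$ have bidegree at most $(2,3)$. The same is true of each $y_jy_{j+1}^2$, because no two consecutive $y$'s were replaced by coordinates on $\AA^m$. So Theorem~\ref{thm:weighted} applies.
\end{proof}

\section{Cubic sections and cubic bundles}\label{sec:proofs}

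We can now prove the results from the introduction. In small dimensions, we will use the fact that a smooth projective variety of positive dimension with an effective canonical divisor is not unirational, and hence not retract rational.

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
Write $\dim Y=r+1$, and choose a nonzero section $\tau$ of $L'\otimes L^{\otimes-3}$. If $r=1$, then $\omega_Y\otimes L^{\otimes 3}$ is globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity. By adjunction, a general member of $|L'|$ then has an effective canonical divisor. So assume that $r\geq 2$.

Let $\xi_0,\dots,\xi_r$ be general sections of $L$. The equations $\xi_1=\cdots=\xi_r=0$ define a smooth irreducible curve. Suppose first that its genus is positive. The section $\xi_0^3\tau$ trivializes $L'$ on an affine open set $M$. Let $C\subseteq M$ be the nonempty curve cut out by the functions $g_i=\xi_i/\xi_0$. Since $L$ is very ample, it has a section $\xi$ such that $t=\xi/\xi_0$ is a local parameter at some point of $C$. This gives an embedding $\CC(C)\subseteq\CC((t))$, so $\Phi=P_{r-1}(t)$ is obstructed over $\CC(C)$ by Theorem~\ref{thm:cubics}. For every $\lambda$, the function $\Phi(\lambda g_1,\dots,\lambda g_r)$ has degree at most $3$ in $t,g_1,\dots,g_r$, and so it extends to a section of $L'$. We conclude by Theorem~\ref{thm:substitution}.

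Now suppose that the genus is zero. By the classification of polarized manifolds of sectional genus zero \cite[(5.10), (12.1)]{Fuj90}, the bundle $L$ embeds $Y$ as a linear space, a quadric, the Veronese surface or a rational normal scroll. Under our assumptions it is a scroll, so
\[
Y=\PP\bigl(\cO_{\PP^1}(a_0)\oplus\cdots\oplus\cO_{\PP^1}(a_r)\bigr),\qquad L=\cO_Y(1),\qquad a_i\geq 1.
\]
If $r=2$, then $\omega_Y\otimes L^{\otimes 3}$ is the pullback of $\cO_{\PP^1}(a_0+a_1+a_2-2)$, and we again conclude by adjunction. Let $r\geq 3$. On a standard chart $\AA^1\times\AA^r$, with coordinates $x,u_1,\dots,u_r$, the sections of $L$ include $1$, $x$, $u_i$ and $xu_i$. The sections of $L^{\otimes 3}$ thus include all polynomials of bidegree at most $(3,3)$. Since $Y$ is toric, we may choose $\tau$ to be a torus eigenvector, and after twisting the description of $Y$ we can write $L'\otimes L^{\otimes -3}=\cO_Y(j)\otimes\cO_{\PP^1}(c)$ with $j\geq0$ and $ja_0+c\geq 0$, where the $a_i$ are ordered so that $a_0$ is the largest. In particular, we may take $\tau$ to be the product of the $j$th power of the fiber coordinate belonging to $\cO_{\PP^1}(a_0)$ with a section of $\cO_{\PP^1}(ja_0+c)$ that vanishes only at $x=\infty$. Choose the chart where this fiber coordinate is nonzero and $x\neq\infty$. Then $\tau$ has no zeros on the chart, so the sections of $L'$ also include all polynomials of bidegree at most $(3,3)$. Proposition~\ref{prop:bidegree} applies with $(m,n)=(1,r)$.
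\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundles}]
For $d=2$, this is case (1) of Proposition~\ref{prop:bidegree}. Let $d\geq 3$. If $m=n=1$, the hypersurface is a curve of genus $(d-1)(e-1)>0$. Otherwise the Segre variety $\PP^m\times\PP^n$ has degree at least $3$, and we apply Theorem~\ref{thm:sections} with $L=\cO(1,1)$ and $L'=\cO(d,e)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
If $d=1$, the projection to $\PP^n$ is birational. If $e\leq 2$, the generic fiber over $\PP^1$ is a linear space or a smooth quadric of positive dimension, and it is rational by Tsen's theorem.

Let $d\geq 2$ and $e\geq 3$. Theorem~\ref{thm:bundles} applies unless $d=2$ and $n\leq 3$. In those cases the canonical bundle is the restriction of $\cO(0,e-n-1)$, which has a nonzero section unless $(n,e)=(3,3)$. The one remaining case is the threefold of bidegree $(2,3)$ in $\PP^1\times\PP^3$. This is a very general cubic surface bundle whose anticanonical divisor is not ample, and it is not stably rational by the theorem of Krylov and Okada \cite{KO20}.
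\end{proof}

\end{document}
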